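\documentclass[10pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,longtable,hyperref}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem*{Problem*}{Problem}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{remark}[Theorem]{Remark}
\newtheorem{notation}[Theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\clB}{\mathcal{B}}
\newcommand{\clF}{\mathcal{F}}
\newcommand{\clG}{\mathcal{G}}
\newcommand{\clO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\db}{\bar\partial}
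\newcommand{\bw}{\mathbf{w}}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\dist{dist}

\begin{document}

\title[Smoothing pseudoholomorphic stable maps]{A criterion for smoothing pseudoholomorphic stable maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,J)$ be an almost complex manifold. We give a necessary and sufficient condition, in every genus, for a ghost component of a $J$-holomorphic stable map to be locally a Gromov limit of maps with smooth domains. For a ghost of genus $g$, nodal or not, the condition involves only the $2g$-jets of the adjacent branches and a finite jet of $J$. For a non-singular ghost it is expressed by an explicit polynomial equation, whose linear part is the residue theorem and whose higher terms come from the Taylor expansion of $J$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,J)$ be a smooth almost complex manifold of real dimension $2N$. A stable $J$-holomorphic map to $X$ may contract a sub-curve of positive genus, and most such maps are not limits of maps from smooth curves. This leads to the following question.

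\begin{Problem*}
Decide, from the behavior of a stable map near its contracted components, whether it is a Gromov limit of pseudoholomorphic maps with smooth domains.
\end{Problem*}

Rezaee and Swaminathan \cite{RS1} pose the algebraic form of this problem, give a sufficient condition, and discuss the symplectic form stated above. The latter was solved in genus $1$ by Zinger \cite{Zi} and in genus $2$ by Niu \cite{Ni}. In higher genus, the known results are obstructions involving first derivatives (see \S\ref{subsec:previous}). Here we give a criterion for all genera and all almost complex structures.

\subsection{Main results}

Let $u:\sC\to X$ be a non-constant stable $J$-holomorphic map.

\begin{Definition}[Smoothability]
The map $u$ is \emph{smoothable} if it is the Gromov limit of $J_\nu$-holomorphic maps from smooth curves, for some almost complex structures $J_\nu\to J$ in $C^\infty$.
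\end{Definition}

A {\bf ghost} of $u$ is a connected component $C$ of the union of the contracted components of $\sC$. It meets the rest of $\sC$ at nodes $p_1,\ldots,p_n$. The germs $u_1,\ldots,u_n$ of $u$ on the other side of these nodes are its {\bf branches}. We call the ghost {\bf locally smoothable} if the restriction of $u$ to a neighborhood of $C$ is a limit as above (Definition \ref{def:local}).

Smoothability implies local smoothability of every ghost. The converse holds if $u$ is simple on its non-constant components and its ghosts of positive genus have distinct images (Proposition \ref{prop:global}). The problem is therefore a local one.

\begin{theoremalph}[see Theorems \ref{thm:determinacy} and \ref{thm:criterion}]\label{thm:A}
Let $(C,p_1,\ldots,p_n)$ be a possibly nodal ghost of arithmetic genus $g\ge1$.
\begin{enumerate}[\normalfont(i)]
\item Its local smoothability depends only on the pointed curve, the $2g$-jets of the branches, and the derivatives of $J$ at $u(C)$ of order less than $8g+4n$.
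\item It is locally smoothable if and only if the point defined by these jets is a limit of zeros, with smooth domain, of the map $\Phi$ in \eqref{eq:Phi}. This is a system of $Ng$ complex equations in finitely many variables.
\end{enumerate}
\end{theoremalph}

The map $\Phi$ is defined by a convergent iteration. When $C$ is non-singular, it can be replaced by a polynomial. Choose coordinates $\zeta_i$ on $C$ at $p_i$ and $z_i$ on the branches. In a chart of $X$, put
\[
a(u)=\big(\partial_{z_i}^l u_i(0)/l!\big)_{1\le i\le n,\ 1\le l\le 2g}.
\]
For any tuple $a=(a_{il})$ of this shape and $t\in\bC^n$, write $t\cdot a=(t_i^la_{il})$. A recursion with $2g$ steps defines the {\bf obstruction polynomial} $\Pi(b)$ in the variables $b_{il},\bar b_{il}$ (Definition \ref{def:Pi}). It depends on a complex structure $j$ on the pointed surface $C$ and on the $(2g-1)$-jet of $J$. Its linear part is
\begin{equation}\label{eq:residue}
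\omega\longmapsto 2\pi\sqrt{-1}\,\sum_{i,l}b_{il}\Res_{p_i}(\zeta_i^{-l}\omega),\qquad \omega\in H^0(C,\omega_C),
\end{equation}
and its other coefficients are iterated integrals over $C$.

\begin{theoremalph}[see Theorem \ref{thm:polynomial}]\label{thm:B}
A non-singular ghost is locally smoothable if and only if the equation $\Pi(t\cdot a)=0$ has a sequence of solutions in which $t\to0$ with all $t_i\ne0$, $a\to a(u)$, and the complex structure on $C$ and the jet of the almost complex structure tend to the given ones.
\end{theoremalph}

Theorem \ref{thm:polynomial} is more precise. It decides the question for any prescribed sequences of domains and almost complex structures, and so it also covers the case where $J$ is kept fixed.

For general attaching points the equation can be solved completely. Let $h:C\dashrightarrow T_{u(C)}X$ be meromorphic with polar divisor $\sum m_ip_i$ and leading coefficients $h_i$. We say that $u$ \emph{matches} $h$ if, whenever $m_i>0$,
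\[
u_i(z)=\mu_ih_iz^{m_i}+O(|z|^{m_i+1})\quad\text{for some }\mu_i\in\bC.
\]

\begin{theoremalph}[see Theorem \ref{thm:general}]\label{thm:C}
Let $C$ be a non-singular ghost of genus $g\ge1$, and suppose that no effective divisor of degree $g$ supported on $\{p_1,\ldots,p_n\}$ is special. Then $C$ is locally smoothable if and only if $u$ matches a non-constant meromorphic map.
\end{theoremalph}

\begin{Example}
A non-singular ghost of genus $g$ attached at one non-Weierstrass point is locally smoothable exactly when the first $g$ derivatives of its branch vanish, whatever $J$ is. At special points the nonlinear terms of $\Pi$ matter. Example \ref{ex:quartic} gives a genus $3$ ghost whose branches are holomorphic for two structures on $\bC^3$, and which can be smoothed keeping the first structure fixed but not the second.
\end{Example}

\subsection{Strategy of the proof}

We cap off the branches by spheres and solve the Cauchy--Riemann equation on the resulting closed curve, modulo an obstruction space of dimension $Ng$. The derivative of the obstruction map degenerates as the nodes form, at rates which depend on all the gluing parameters. For this reason we do not attempt to isolate a leading term.

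Instead, we estimate the elements $\psi$ of the cokernel. Each one is a meromorphic $1$-form with values in an almost flat holomorphic bundle. A degree count then shows that $\psi$ grows no faster than $|z|^{-2g-1/2}$ along a branch, however the curve degenerates. So $\psi$ does not detect changes of the branches of order greater than $2g$. A maximum principle gives a similar statement for changes of $J$. Given two sets of data with the same jets, we join them by a path and carry solutions along it by an ordinary differential equation whose speed, in the jet variables, tends to zero. This proves Theorem \ref{thm:A}. For Theorem \ref{thm:B}, one end of the path is an explicit approximate solution.

\subsection{Relations to previous work}\label{subsec:previous}

In algebraic geometry, the genus $1$ obstruction is due to Vakil \cite{Va}, and genus $2$ is treated in \cite{HLN,BC}. In any genus, Rezaee and Swaminathan prove that their \emph{model ghosts} can be smoothed \cite{RS1}, and they find a first order residue obstruction \cite{RS2}. The necessity in Theorem \ref{thm:C} follows the leading term idea of \cite{RS2}. Corollary \ref{cor:model} extends the smoothability of model ghosts to almost complex targets under a numerical hypothesis.

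In symplectic geometry, the analysis of ghosts began with Ionel \cite{Io} and continued in \cite{Zi,Ni}. Doan and Walpuski \cite{DW} and Ekholm and Shende \cite{ES} obtained first order obstructions in any genus. Xu \cite{Xu} constructs reduced invariants by a route which avoids such obstructions.

Several tools are borrowed. The obstruction map is a Kuranishi map as in \cite{FO}, and the local discs go back to \cite{NW}. The gauge transformations are those of the similarity principle \cite{FHS}, and the truncation estimate is from \cite{BG}. Proving finite determinacy along a path is Mather's method \cite{Ma}.

\subsection{Future directions}

We do not obtain a polynomial equation for nodal ghosts. It would be interesting to assemble one from the obstruction polynomials of the irreducible components. We also do not treat ghosts with Lagrangian boundary.

\subsection*{Structure of the paper}

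Section \ref{sec:review} sets up the local problem. Theorem \ref{thm:A} is proved in section \ref{sec:criterion}, and Theorems \ref{thm:B} and \ref{thm:C} in section \ref{sec:polynomial}. Appendix \ref{app:cokernel} contains the cokernel estimates. Appendix \ref{app:standard} supplies two standard arguments used in section \ref{sec:review}.

\subsection*{Conventions}

Gromov convergence is understood as in \cite{FO}. The domains converge in a versal deformation of the limit curve, and the maps converge uniformly, and in $C^\infty$ away from the nodes. Assertions about sequences hold for all large $\nu$. The symbol $\lesssim$ denotes an inequality up to a constant independent of $\nu$, of the gluing parameters and of the maps involved.

\section{Review of local analysis}\label{sec:review}

We describe the equation in a chart in \S\ref{subsec:discs} and the domains in \S\ref{subsec:plumbing}. The obstruction map is introduced in \S\ref{subsec:obstruction}, and \S\ref{subsec:global} compares the local and global problems.

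\subsection*{Notation for this section}
\begin{longtable}{rl}
$(C,p_1,\ldots,p_n)$ & Ghost of arithmetic genus $g$. We put $k=2g$.\\
$A$, $F_A$ & Coefficient and its Cauchy--Riemann operator \eqref{eq:CR}.\\
$P_a$ & Taylor polynomial with holomorphic jet $a$ (\S\ref{subsec:discs}).\\
$w[f,A]$ & Pseudoholomorphic disc (Lemma \ref{lem:discs}).\\
$S_\tau$, $S_\tau(r)$, $\beta$ & Plumbed curve, open subset, cutoff (Notation \ref{not:plumbing}).\\
$\Theta_\tau$ & Obstruction map (Lemma \ref{lem:kuranishi}).
\end{longtable}

\subsection{Coefficients and discs}\label{subsec:discs}

Take a chart centered at $x\in X$ in which $J(x)$ is standard. In it, $J$-holomorphic maps are the solutions of
\begin{equation}\label{eq:CR}
F_A(v):=\db v-A(v)\overline{\partial v}=0,
\end{equation}
where $A$ is a smooth function with values in complex $N\times N$ matrices and $A(0)=0$. We call any such function on the closed unit ball of $\bC^N$ a \emph{coefficient}. Near $0$, coefficients correspond bijectively to almost complex structures which are standard at $0$.

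Let $(J',x')$ be close to $(J,x)$, and let $J'$ have matrix function $A'$ in this chart. Composing the chart with $y\mapsto(y-x')-A'(x')\overline{(y-x')}$ gives a coefficient $A_{J',x'}$ close to $A$. All coefficients below range over a fixed $C^\infty$-bounded set.

The \emph{holomorphic jet} of a germ $v(z)$ with $v(0)=0$ is $a=(\partial_z^lv(0)/l!)_{1\le l\le k}$. Since $A(0)=0$, equation \eqref{eq:CR} expresses $\db$ of each homogeneous Taylor term of $v$ through the lower ones. Hence the Taylor polynomial of degree $k$ of a solution is determined by $a$ and the $(k-1)$-jet of $A$. We denote it by $P_a$. The same notation is used for $n$-tuples of germs.

\begin{Lemma}[Discs, cf.\ \cite{NW}]\label{lem:discs}
On $\{|z|\le3\}$, the solutions of \eqref{eq:CR} which vanish at $0$ and are small in $C^{k+2,1/2}$ are parametrized by the small holomorphic maps $f$ with $f(0)=0$. The solution $w[f,A]$ has the same holomorphic jet as $f$. It depends smoothly on $f$ and on parameters in $A$, and continuously on $A$.
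\end{Lemma}

\begin{proof}
Let $T$ be the Cauchy transform, corrected by a polynomial in $z$ so that $\partial_z^lT\alpha(0)=0$ for $0\le l\le k$. Apply the inverse function theorem at $0$ to the map $w\mapsto f=w-T(A(w)\overline{\partial w})$.
\end{proof}

\subsection{Local smoothings}\label{subsec:plumbing}

\begin{notation}\label{not:plumbing}
Attach a sphere $E_i=\bP^1$, with coordinate $z_i$, to $C$ by identifying $z_i=0$ with $p_i$. Call the result $S_0$. On each irreducible component $Z$ of $C$, fix a non-special point $q_Z$ and a small disc around it. Let $q$ be one of these points. Fix disjoint coordinate discs of radius greater than $1$ at the special points, away from the discs around the $q_Z$. The coordinate at $p_i$ is $\zeta_i$.

Let $j$ be a holomorphic parameter for a versal deformation of the pointed normalization of $C$, given by Beltrami differentials which vanish on all these discs. Replacing each node $zw=0$ of $S_0$ by the \emph{neck} $\{zw=t_e,\ |z|,|w|\le1\}$ gives a holomorphic family $S_\tau$ of curves of genus $g$, where $\tau=(j,(t_e))$. At $p_i$ the equation is $z_i\zeta_i=t_i$. We call $\tau$ \emph{generic} if all $t_e\ne0$. Put
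\[
S_\tau(r)=S_\tau\setminus\textstyle\bigcup_i\{r\le|z_i|\le\infty\}.
\]
Fix a cutoff function $\beta$ of the $|z_i|$, equal to $1$ on $S_\tau(1)$ and supported in $S_\tau(2)$.
\end{notation}

From now on the branches $u_i(z_i)$ may be any germs of solutions of \eqref{eq:CR} with $u_i(0)=0$, including constant ones. Together with the zero map on $C$, they define a map $u$ on some $S_0(r)$.

\begin{Definition}[Local smoothing]\label{def:local}
Let $A_\nu\to A$ in $C^\infty$. A \emph{local smoothing of $u$ along $(A_\nu)$} consists of generic parameters $\tau_\nu\to0$ and maps $u_\nu:S_{\tau_\nu}(r)\to\bC^N$, for a fixed $r>0$, which converge to $u$ and satisfy $F_{A_\nu}(u_\nu)=0$ and $u_\nu(q)=0$. The ghost is \emph{locally smoothable} if $u$ has a local smoothing along some such sequence.
\end{Definition}

\begin{remark}\label{rem:shrink}
Multiplying the coordinates $z_i$ by a large constant makes the branches as small as we wish on $\{|z_i|\le4\}$, and lets us take $r=4$. It rescales $t_i$ and $a(u)$ but leaves $t\cdot a(u)$ unchanged. The thresholds for smallness below are not affected by this operation, so we always assume that it has been carried out.
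\end{remark}

\subsection{The obstruction map}\label{subsec:obstruction}

Give $S_\tau$ a conformal metric which is cylindrical on the necks and varies smoothly with $\tau$ elsewhere. Let $\varrho=\max(|z|,|w|)$ on the necks and $\varrho=1$ elsewhere. For $1$-forms $\alpha$ and continuous functions $\xi$, set
\[
\|\alpha\|^4=\int|\alpha|^4\varrho^{-2},\qquad \|\xi\|_1=\sup|\xi|+\|d\xi\|.
\]
On the half-neck $|z|\ge|w|$, the first norm is the Euclidean $L^4$ norm in the coordinate $z$. The H\"older and Sobolev inequalities give
\begin{equation}\label{eq:osc}
\int|\alpha|\lesssim\|\alpha\|,\qquad \operatorname{osc}_{\{\varrho\le r\}}\xi\lesssim r^{1/2}\|d\xi\|\quad\text{on each neck.}
\end{equation}

Choose $g$ smooth $(0,1)$-forms, supported in the discs around the $q_Z$, which form a basis of $H^1(C,\clO_C)$. This is possible because a section of $\omega_C$ vanishing on these discs is zero. For $\theta\in(\bC^N)^g$, let $e(\theta)$ be the corresponding $\bC^N$-valued form.

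\begin{Lemma}[Uniform estimate]\label{lem:linear}
For $\tau$ near $0$, the map $(\xi,\theta)\mapsto\db\xi+e(\theta)$, on pairs with $\xi(q)=0$, is an isomorphism onto the $(0,1)$-forms of finite norm, and
\[
\|\xi\|_1+|\theta|\lesssim\|\db\xi+e(\theta)\|.
\]
The same holds on $C$, with the complex structure $j$.
\end{Lemma}

The proof is in \S\ref{subsec:linear-proof}. We refer to $\bC^N$-valued $(0,1)$-forms of finite norm as \emph{sources}.

\begin{Lemma}[Obstruction map]\label{lem:kuranishi}
For every small source $\sigma$ on $S_\tau$, there is a unique pair $(v,\theta)$ with $\|v\|_1<\infty$ and $\sup|v|$ small such that
\[
F_A(v)+e(\theta)=\sigma,\qquad v(q)=0.
\]
Write $\Theta_\tau(\sigma,A)=\theta$. The following properties hold.
\begin{enumerate}[\normalfont(i)]
\item We have $\|v\|_1+|\theta|\lesssim\|\sigma\|$, and $(v,\theta)$ is smooth in $\sigma$ and in parameters in $A$.
\item Let $\tau_\nu\to0$ and $A_\nu\to A$, and let small sources $\sigma_\nu$ converge to $\sigma$ in $L^4_{\rm loc}$ away from the nodes. Then $v_\nu$ converges, uniformly and weakly in $W^{1,4}_{\rm loc}$, to the solution $v$ on $S_0$ with source $\sigma$. If $\sigma$ vanishes on $C$, then so does $v$.
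\end{enumerate}
\end{Lemma}

\begin{proof}
Write the equation as $\db v+e(\theta)=\sigma+A(v)\overline{\partial v}$. We have $\|A(v)\overline{\partial v}\|\lesssim\sup|v|\,\|dv\|$, so Lemma \ref{lem:linear} gives the bound in (i) for any solution with $\sup|v|$ small. Existence, uniqueness and smoothness follow from the contraction principle.

In (ii), the $v_\nu$ are equicontinuous by \eqref{eq:osc}. Any subsequential limit solves the equation on $S_0$, so it equals $v$. The last assertion follows from the same bound on $C$.
\end{proof}

In particular, suppose that the $\tau_\nu$ in (ii) are generic, that $\sigma_\nu=0$ on $S_{\tau_\nu}(1)$, and that $\Theta_{\tau_\nu}(\sigma_\nu,A_\nu)=0$. Then, by elliptic regularity, the $v_\nu$ form a local smoothing of $v$ along $(A_\nu)$.

\subsection{Local-to-global principle}\label{subsec:global}

We call a stable map \emph{simple} if its non-constant components are not multiple covers and have distinct images.

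\begin{Proposition}\label{prop:global}
Let $u:\sC\to X$ be a non-constant stable map. Consider the following condition: there are $J_\nu\to J$ such that each ghost $C$ of positive genus has a local smoothing along $(A_{J_\nu,x_\nu})$, for some $x_\nu\to u(C)$. This condition is necessary for smoothability, and it is sufficient if $u$ is simple.
\end{Proposition}

The proof is in \S\ref{subsec:global-proof}. If the ghosts of positive genus have distinct images, then $J_\nu$ can be chosen independently near each image. In that case the condition just says that each of them is locally smoothable. For non-simple $u$, the proof still gives a smoothing which solves the equation up to an inhomogeneous term that tends to zero and is supported away from the ghosts and nodes.

\section{Local criterion for smoothability}\label{sec:criterion}

Here $C$ is any ghost with $g\ge1$. We state the cokernel estimates in \S\ref{subsec:cokernel}, use them to transport solutions in \S\ref{subsec:transport}, and prove Theorem \ref{thm:A} in \S\ref{subsec:determinacy}.

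\subsection*{Notation for this section}
\begin{longtable}{rl}
$L$ & The integer $8g+4n$.\\
$y_1,\ldots,y_L$ & Auxiliary points of $C$ (Notation \ref{not:points}).\\
$\Omega$, $\rho_\Omega$ & A piece of $S_\tau$ and its size (Notation \ref{not:points}).\\
$D$, $\psi$ & Linearized operator and cokernel element (\S\ref{subsec:cokernel}).\\
$\clB$ & Coefficients which are real polynomials of degree less than $L$.
\end{longtable}

\subsection{Cokernel elements}\label{subsec:cokernel}

\begin{notation}\label{not:points}
Let $d_Z\ge1$ be the degree of $\omega_{S_0}$ on the component $Z$ of $C$, so that $\sum d_Z=2g-2+n$. Choose a list $y_1,\ldots,y_L$ of the points $q_Z$ in which $y_1=y_2=q$ and each $q_Z$ occurs at least $4d_Z$ times among $y_3,\ldots,y_L$.

A \emph{piece} $\Omega$ of $S_\tau$ is either a connected component of $\{\varrho\ge1/4\}$, or a segment of length $1$ of a neck, contained in $\{\varrho\le1/2\}$. Suppose that $C$ is non-singular. Then it gives a single piece $\Omega_C$ of the first kind. We put $|t|=\max_i|t_i|$ and $\rho_{\Omega_C}=|t|$, and we put $\rho_\Omega=|t|+\sup_\Omega|z_i|$ for a segment $\Omega$ of the $i^{\rm th}$ neck.
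\end{notation}

Let $\tau$ be generic and let $v$ be a solution from Lemma \ref{lem:kuranishi}. The linearization of $F_A$ at $v$ is
\[
D\xi=\db\xi-A(v)\overline{\partial\xi}-(dA(v)\xi)\,\overline{\partial v}.
\]
Let $\lambda\neq0$ be a real linear form on $\bC^{Ng}$. By $L^4$ duality there is a $(\bC^N)^\vee$-valued $(1,0)$-form $\psi$ such that
\[
\lambda(\partial_\sigma\Theta_\tau\cdot\eta)=\langle\psi,\eta\rangle:=\operatorname{Re}\int\psi\wedge\eta
\]
for all sources $\eta$. We call $\psi$ a \emph{cokernel element}. It is nonzero, since $\partial_\sigma\Theta_\tau\circ e$ is the identity. Differentiating the equation of Lemma \ref{lem:kuranishi} gives
\begin{equation}\label{eq:cokernel}
\langle\psi,D\xi\rangle=0\ \text{ if }\xi(q)=0,\qquad \lambda(\partial_A\Theta_\tau\cdot\dot A)=\langle\psi,\dot A(v)\overline{\partial v}\rangle.
\end{equation}

\begin{Lemma}[Cokernel estimates]\label{lem:cokernel}
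Suppose that $\|v\|_1$ is small. After rescaling $\lambda$, the following statements hold.
\begin{enumerate}[\normalfont(i)]
\item On the neck at $p_i$, where $|\zeta_i|\le1/2$, we have $|\psi|\lesssim|z_i|^{-k-1/2}$. Any sequence of such $\psi$ with $\tau\to0$ has a subsequence converging locally uniformly on $\bigsqcup(E_i\setminus\{0\})$ to a nonzero limit.
\item If $C$ is non-singular, then $|\psi|\lesssim|t|^{-k-1/2}|\zeta_i|$ on the same part of the neck, and $\|\psi\|_{L^{4/3}(\Omega_C)}\lesssim|t|^{-k-1/2}$.
\item If $F_A(v)=0$ on $S_\tau(1)$, then $|\psi|\prod_{l=2}^L|v-v(y_l)|\lesssim1$ on $S_\tau(1/2)$.
\end{enumerate}
\end{Lemma}

This is proved in Appendix \ref{app:cokernel}.

\subsection{Transport of solutions}\label{subsec:transport}

We need Kergin interpolation, in the form given in \cite{Mi}. Let $R$ be a smooth function on a ball and let $c=(c_1,\ldots,c_L)$ be points of the ball, not necessarily distinct. Define
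\[
\mathcal K_cR(y)=\sum_{m=0}^{L-1}\int_{[c_1,\ldots,c_{m+1}]}d^mR\,(y-c_1,\ldots,y-c_m).
\]
Each integral is taken over the standard simplex, mapped affinely to the listed vertices. Then $\mathcal K_cR$ is a polynomial of degree less than $L$, it is smooth in $c$, and $\mathcal K_0R$ is the Taylor polynomial. The remainder is $\int_{[c_1,\ldots,c_L,y]}d^LR\,(y-c_1,\ldots,y-c_L)$, so
\begin{equation}\label{eq:kergin}
|R(y)-\mathcal K_cR(y)|\lesssim\|R\|_{C^L}\prod_{l=1}^L|y-c_l|.
\end{equation}

For the next proposition we fix the following data.
\begin{enumerate}[(a)]
\item Generic parameters $\tau_\nu\to0$, and coefficients $A_\nu\to A$ and $R_\nu\to R$ with $R(y)=O(|y|^L)$. Put $A^s=A+sR$. The polynomials $P_a$ are the same for all $A^s$.
\item A closed ball $\Lambda$, with center $a^0$, in the space of $n$-tuples of holomorphic jets.
\item A smooth family of small maps $w_{s,a}:S_0\to\bC^N$, for $(s,a)\in[0,1]\times\Lambda$, which vanish on $C$ and have $k$-jets $P_a$ at the points $0\in E_i$.
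\item Small sources $\sigma_{\nu,s,a}$ on $S_{\tau_\nu}$, smooth in $(s,a)$. They converge to $F_{A^s}(w_{s,a})$ in $L^4_{\rm loc}$ away from the nodes, together with their first derivatives in $(s,a)$, uniformly in $(s,a)$.
\end{enumerate}

\begin{Proposition}[Transport]\label{prop:transport}
Assume one of the following.
\begin{enumerate}[\normalfont(I)]
\item All the sources vanish on $S_{\tau_\nu}(1)$.
\item The ghost is non-singular, $R_\nu=0$, and the first derivatives $\eta$ of the sources in $(s,a)$ satisfy $\|\eta\|_{L^4(\Omega)}\lesssim\rho_\Omega^{k+1}$ on all pieces $\Omega\subset S_{\tau_\nu}(1)$.
\end{enumerate}
Suppose that $\Theta_{\tau_\nu}(\sigma_{\nu,0,a_\nu},A_\nu)=0$ for some $a_\nu\to a^0$. Then there are $a'_\nu\to a^0$ and $B_\nu\to0$ in $\clB$ such that
\[
\Theta_{\tau_\nu}(\sigma_{\nu,1,a'_\nu},\,A_\nu+R_\nu+B_\nu)=0.
\]
If $R_\nu=0$, then $B_\nu=0$.
\end{Proposition}

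We divide the proof into four parts.

\subsubsection{Set up for the proof}

For $B$ in the unit ball of $\clB$, put
\[
\Psi_\nu(s,a,B)=\Theta_{\tau_\nu}(\sigma_{\nu,s,a},\,A_\nu+sR_\nu+B).
\]
Let $v$ be the corresponding solution and let $c=(v(y_1),\ldots,v(y_L))$. Define
\[
Y_\nu=-\mathcal K_cR_\nu,\qquad V_\nu=\partial_s\Psi_\nu+\partial_B\Psi_\nu\cdot Y_\nu.
\]
Since $c_1=0$, \eqref{eq:kergin} gives $Y_\nu(0)=0$, so $Y_\nu\in\clB$. By Lemma \ref{lem:kuranishi}(ii), $c\to0$ uniformly in $(s,a,B)$. As $\mathcal K_0R=0$, it follows that $\delta_\nu:=\sup|Y_\nu|\to0$.

Let $Z_\nu$ be the compact set where $\Psi_\nu=0$ and $|B|\le\delta_\nu$. We claim that there are $\kappa_\nu\to0$ such that, on $Z_\nu$ and for all $\lambda\ne0$,
\begin{equation}\label{eq:claim}
\lambda\circ\partial_a\Psi_\nu\ne0\qquad\text{and}\qquad|\lambda(V_\nu)|\le\kappa_\nu\,|\lambda\circ\partial_a\Psi_\nu|.
\end{equation}

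To prove this, take any points of $Z_\nu$ and any $\lambda_\nu\neq0$ along a subsequence. Let $\psi_\nu$ be the cokernel elements, scaled as in Lemma \ref{lem:cokernel}. After passing to a further subsequence, the points converge to some $(s,a,0)$, the solutions $v_\nu$ converge to $w=w_{s,a}$, and $\psi_\nu\to\psi\ne0$ on $\bigsqcup(E_i\setminus\{0\})$. It suffices to show that $\lambda_\nu(V_\nu)\to0$ and that $\lambda_\nu\circ\partial_a\Psi_\nu$ has a nonzero limit.

\subsubsection{Contribution of the ghost}

By \eqref{eq:cokernel},
\[
\lambda_\nu(V_\nu)=\big\langle\psi_\nu,\ \partial_s\sigma_\nu+(R_\nu+Y_\nu)(v_\nu)\overline{\partial v_\nu}\big\rangle,\qquad \lambda_\nu\circ\partial_a\Psi_\nu=\langle\psi_\nu,\partial_a\sigma_\nu\rangle.
\]
We estimate the parts of these integrals over $S_{\tau_\nu}(r)$, for small $r$.

In case (I), only the term containing $R_\nu+Y_\nu$ contributes. Since $\Psi_\nu=0$, Lemma \ref{lem:cokernel}(iii) applies. Together with \eqref{eq:kergin}, it bounds the integrand by a constant times $|v_\nu||dv_\nu|$. By \eqref{eq:osc}, the integral is $\lesssim\sup_{S_{\tau_\nu}(r)}|v_\nu|$, whose limit is $O(r)$.

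In case (II), Lemma \ref{lem:cokernel}(ii) shows that $\Omega_C$ contributes $O(|t|^{1/2})$. It also shows that a neck segment on which $|z_i|\le|t|$ contributes $O(|t|^{1/2}\sup|\zeta_i|)$. By Lemma \ref{lem:cokernel}(i), any other segment contributes $O(\sup|z_i|^{1/2})$. Summing these geometric series gives $O(|t|^{1/2}+r^{1/2})$.

Outside $S_{\tau_\nu}(r)$ we can pass to the limit directly. Let $D$ now be the linearization of $F_{A^s}$ at $w$. Then $\partial_s(F_{A^s}(w))+R(w)\overline{\partial w}=D\partial_sw$. Letting $\nu\to\infty$ and then $r\to0$, we obtain
\begin{equation}\label{eq:limits}
\lambda_\nu(V_\nu)\to\langle\psi,D\partial_sw\rangle,\qquad\lambda_\nu\circ\partial_a\Psi_\nu\to\langle\psi,D\partial_aw\rangle.
\end{equation}
These integrals are taken over $\bigsqcup E_i$. They converge absolutely, because $D\partial_sw$ and $D\partial_aw$ are $O(|z_i|^{k+1})$ in the cylindrical metric.

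\subsubsection{Evaluating the limits}

By \eqref{eq:cokernel}, $\psi$ annihilates $D\xi$ for all smooth $\xi$ on $\bigsqcup E_i$ which vanish near the points $z_i=0$. It then also annihilates $D\xi$ for all smooth $\xi=O(|z_i|^{k+1})$. Indeed, cutting off such a $\xi$ at radius $r$ changes the pairing by $O(r^{1/2})$, by Lemma \ref{lem:cokernel}(i). The $k$-jets of $w_{s,a}$ do not depend on $s$, so the first limit in \eqref{eq:limits} is zero.

Suppose that the second limit is zero too. Let $\eta$ be a smooth source on $\bigsqcup E_i$ which vanishes near the points $z_i=0$. On a sphere $\db$ is surjective, and $D$ is a small perturbation of it. Hence $\eta=D\xi$ for a smooth $\xi$ vanishing at these points. Let $\dot a$ be the holomorphic jet of $\xi$. The operator $D-\db$ does not lower the order of vanishing. Comparing Taylor terms degree by degree therefore gives $\xi-\partial_aw\cdot\dot a=O(|z_i|^{k+1})$. Thus $\langle\psi,\eta\rangle=0$ for all such $\eta$, which contradicts $\psi\ne0$. This proves \eqref{eq:claim}.

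\subsubsection{Completing the proof}

By \eqref{eq:claim}, $\partial_a\Psi_\nu$ is surjective near $Z_\nu$. Let $W_\nu$ be the solution of least norm of $\partial_a\Psi_\nu\cdot W_\nu=-V_\nu$. It is smooth near $Z_\nu$, and $|W_\nu|\le\kappa_\nu$ on $Z_\nu$ by \eqref{eq:claim}.

The vector field $(1,W_\nu,Y_\nu)$ in the variables $(s,a,B)$ annihilates $\Psi_\nu$. Its integral curve from $(0,a_\nu,0)$ therefore stays in $Z_\nu$, with $|B|\le s\delta_\nu$ and $|a-a_\nu|\le s\kappa_\nu$. In particular it does not reach the boundary of $\Lambda$, and so it exists up to $s=1$. Its endpoint is the required $(1,a'_\nu,B_\nu)$.\qed

\subsection{Finite determinacy and the criterion}\label{subsec:determinacy}

\begin{Theorem}[Finite determinacy]\label{thm:determinacy}
Let $A_\nu\to A$ and $A'_\nu\to A'$ be coefficients with $A'-A=O(|y|^L)$. Let $u$ and $u'$ be tuples of branches for $A$ and $A'$ with $a(u)=a(u')$. Suppose that $u$ has a local smoothing along $(A_\nu)$. Then $u'$ has a local smoothing, with the same parameters $\tau_\nu$, along $(A'_\nu+B_\nu)$ for some $B_\nu\to0$ in $\clB$. If $A'_\nu=A_\nu$, then $B_\nu=0$.
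\end{Theorem}

\begin{proof}
Put $R_\nu=A'_\nu-A_\nu$ and $a^0=a(u)$, and let $u_\nu$ be the given local smoothing. By Remark \ref{rem:shrink} and Lemma \ref{lem:discs}, we can write $u=w[f,A]$ and $u'=w[f',A']$ on the branches. Let $f_a$ be the tuple of polynomials $\sum_la_{il}z_i^l$. For $a$ in a small ball around $a^0$, define
\begin{align*}
w_{s,a}&=\beta\,w\big[(1-s)f+sf'+f_{a-a^0},\,A^s\big],\\
\sigma_{\nu,s,a}&=F_{A^s}(w_{s,a})+(1-s)\big(F_{A_\nu}(\beta u_\nu)-F_A(\beta u)\big).
\end{align*}
These sources are supported where $1\le|z_i|\le2$, and the second summand tends to zero. So we have data (a)--(d) satisfying (I).

Since $\sigma_{\nu,0,a^0}=F_{A_\nu}(\beta u_\nu)$, the uniqueness in Lemma \ref{lem:kuranishi} shows that its obstruction is zero. Proposition \ref{prop:transport} now gives solutions with zero obstruction for the coefficients $A'_\nu+B_\nu$. They converge to $w_{1,a^0}=\beta u'$, and so they form a local smoothing of $u'$.
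\end{proof}

Let $A^\circ\in\clB$ be the Taylor polynomial of $A$. For small $a$ and small $B\in\clB$, define
\begin{equation}\label{eq:Phi}
\Phi(\tau,a,B)=\Theta_\tau\big(F_{A^\circ}(\beta\,w[f_a,A^\circ]),\ A^\circ+B\big)\in\bC^{Ng}.
\end{equation}

\begin{Theorem}[Local criterion]\label{thm:criterion}
The ghost is locally smoothable if and only if $(0,a(u),0)$ lies in the closure of the set of zeros $(\tau,a,B)$ of $\Phi$ with $\tau$ generic.
\end{Theorem}

\begin{proof}
Put $u^\circ=w[f_{a(u)},A^\circ]$. Suppose that $u$ has a local smoothing. Run the preceding proof with $u'=u^\circ$ and $A'_\nu=A^\circ$. It produces zeros $(\tau_\nu,a'_\nu,B_\nu)$ of $\Phi$ with the required limit. Conversely, such zeros give a local smoothing of $u^\circ$ along $(A^\circ+B_\nu)$. Theorem \ref{thm:determinacy} then gives a local smoothing of $u$.
\end{proof}

Comparing with the constant map gives a first application.

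\begin{Corollary}
If all branches are $O(|z_i|^{2g+1})$, then $u$ has a local smoothing along every sequence $A_\nu\to A$, with any generic parameters $\tau_\nu\to0$.
\end{Corollary}

\section{Non-singular ghosts}\label{sec:polynomial}

Now let $C$ be non-singular, with $g\ge1$. For generic $\tau=(j,t)$, the curve $S_\tau$ is just $C$ with the complex structure $j$, and $z_i=t_i/\zeta_i$. We construct the obstruction polynomial in \S\ref{subsec:Pi}, prove Theorem \ref{thm:B} in \S\ref{subsec:proofB}, and solve the resulting equation in some cases in \S\ref{subsec:examples}.

\subsection*{Notation for this section}
\begin{longtable}{rl}
$b=(b_{il})$ & Variables in $\bC^N$, for $1\le i\le n$ and $1\le l\le k$.\\
$\fm$, $\bw$ & Monomial in $b,\bar b$ and its weight (Definition \ref{def:Pi}).\\
$\clF_\bw$, $\clG_\bw$ & Functions and forms of weight $\bw$ (Notation \ref{not:classes}).\\
$U$, $\Pi$ & Approximate solution and obstruction polynomial (Definition \ref{def:Pi}).
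\end{longtable}

\subsection{The obstruction polynomial}\label{subsec:Pi}

\begin{notation}\label{not:classes}
Let $\bw=(w_1,\ldots,w_n)$ be non-negative integers, with sum $|\bw|$. Denote by $\clF_\bw$ the space of $W^{1,4}_{\rm loc}$ functions on $C\setminus\{p_1,\ldots,p_n\}$ which near each $p_i$ have the form
\[
Q_i+\zeta_i^{-w_i}\phi,\qquad\phi\in W^{1,4},\quad\phi(p_i)=0.
\]
Here the \emph{leading part} $Q_i$ is a homogeneous polynomial of degree $w_i$ in $\zeta_i^{-1},\bar\zeta_i^{-1}$. Denote by $\clG_\bw$ the space of $L^4_{\rm loc}$ forms of type $(0,1)$ which near each $p_i$ have the form $\db Q_i+\zeta_i^{-w_i}\alpha$, with $Q_i$ as before and $\alpha\in L^4$. The Sobolev spaces here use the Euclidean metric in $\zeta_i$.
\end{notation}

Hardy's inequality gives $\phi/\zeta_i\in L^4$. It follows that $\clF_\bw$ is closed under conjugation and that
\[
\db\clF_\bw\subset\clG_\bw,\qquad\clF_\bw\clF_{\bw'}\subset\clF_{\bw+\bw'},\qquad\clF_\bw\,\clG_{\bw'}\subset\clG_{\bw+\bw'}.
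\]
All these operations respect leading parts.

\begin{Lemma}\label{lem:solve}
Let $\alpha\in\clG_\bw$, and let a number $\gamma_i$ be given for each $i$ with $w_i>0$. There are $f\in\clF_\bw$ and $\theta$ such that $\db f+e(\theta)=\alpha$, $f(q)=0$, and $\zeta_i^{-w_i}$ has coefficient $\gamma_i$ in the leading part of $f$. They are given by a linear operator which is bounded uniformly in $j$.
\end{Lemma}

\begin{proof}
If $w_i>0$, the leading part $Q_i$ is determined by $\alpha$ and $\gamma_i$. If $w_i=0$, take $Q_i=0$ for the moment. Let $T_0$ be the Cauchy transform on $\{|\zeta_i|\le1\}$, minus its value at $0$. Then
\[
f_i=Q_i+\zeta_i^{-w_i}\,T_0\big(\zeta_i^{w_i}(\alpha-\db Q_i)\big)
\]
solves $\db f_i=\alpha$ near $p_i$. Fix cutoff functions $\chi_i$ on these discs. The form $\alpha-\db\sum\chi_if_i$ vanishes near each $p_i$, so by Lemma \ref{lem:linear} it equals $\db\xi+e(\theta)$ with $\xi\in W^{1,4}(C)$ and $\xi(q)=0$. Take $f=\sum\chi_if_i+\xi$.
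\end{proof}

Note that $\theta$ is computed from the identity $\int e(\theta)\wedge\omega=\int(\alpha-\db\sum\chi_if_i)\wedge\omega$, for holomorphic $1$-forms $\omega$.

\begin{Definition}[Obstruction polynomial]\label{def:Pi}
Give the components of $b_{il}$ and $\bar b_{il}$ the weight whose $i^{\rm th}$ entry is $l$ and whose other entries are $0$. Summing over the monomials $\fm$ of weight $\bw$ with $1\le|\bw|\le k$, put
\[
U(b)=\sum\fm(b)\,U_\fm,\qquad\Pi(j,A;b)=\sum\fm(b)\,\theta_\fm.
\]
Here $U_\fm\in\clF_\bw^N$ and $\theta_\fm$ are defined by induction on $|\bw|$, using Lemma \ref{lem:solve} to solve
\[
\db U_\fm+e(\theta_\fm)=\text{the coefficient of $\fm$ in the Taylor expansion of }A(U)\overline{\partial U}.
\]
If $\fm$ is a component of $b_{il}$, we take $\gamma_i$ to be the corresponding basis vector of $\bC^N$. In all other cases $\gamma_i=0$.
\end{Definition}

Since $A(0)=0$, the right side involves only monomials of smaller weight and the $(k-1)$-jet of $A$. It vanishes when $\fm$ is linear. Stokes' theorem then shows that the linear part of $\Pi$, viewed as the functional $\omega\mapsto\int e(\Pi)\wedge\omega$, is \eqref{eq:residue}. If $A=0$, there are no other terms.

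\subsection{The polynomial criterion}\label{subsec:proofB}

\begin{Theorem}\label{thm:polynomial}
Let $A_\nu\to A$, and let $\tau_\nu=(j_\nu,t_\nu)\to0$ be generic. Then $u$ has a local smoothing along $(A_\nu)$ with parameters $\tau_\nu$ if and only if there are $a_\nu\to a(u)$ such that
\[
\Pi(j_\nu,A_\nu;\,t_\nu\cdot a_\nu)=0.
\]
\end{Theorem}

\begin{proof}
By Remark \ref{rem:shrink}, we may assume that $a^0=a(u)$ is small. For $a$ in a small ball around $a^0$, form $U$ and $\Pi$ using $j_\nu$, $A_\nu$ and $b=t_\nu\cdot a$. Define
\[
\sigma^1_{\nu,a}=F_{A_\nu}(\beta U)+e(\Pi),\qquad w^1_a=\beta P_a.
\]
We establish three properties of these sources.

First, $\Theta_{\tau_\nu}(\sigma^1_{\nu,a},A_\nu)=\Pi$. To see this, let $\fm$ have weight $\bw$. On a cylinder of length $1$ in the region $|\zeta_i|\le1$, $|z_i|\le2$, the definition of $\clF_\bw$ gives
\begin{equation}\label{eq:size}
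\|\fm(b)U_\fm\|_{W^{1,4}}\lesssim|\fm(a)|\,|t|^{|\bw|-w_i}\sup|z_i|^{w_i}.
\end{equation}
After subtracting the leading part of $U_\fm$, the bound improves by a factor $\sup|\zeta_i|^{1/2}$. On $\Omega_C$ the bound is $|\fm(a)||t|^{|\bw|}$. Hence $dU$ is $O\big(|a|(|z_i|+|\zeta_i|^{1/2})\big)$ in $L^4$ on each such cylinder.

The terms with $w_i>0$ are $O(|a||z_i|)$, so they have weighted norm $O(|a|)$ on the neck. The terms with $w_i=0$ are $O(|a|)$ in $W^{1,4}$ of the $\zeta_i$-disc, and this norm dominates the weighted norm by \eqref{eq:half}. Thus $\|\beta U\|_1\lesssim|a|$, and also $|\Pi|\lesssim|a||t|$. So $\sigma^1_{\nu,a}$ is small, and the assertion follows from the uniqueness in Lemma \ref{lem:kuranishi}.

Second, $\sigma^1_{\nu,a}$ converges to $F_A(w^1_a)$, as required in (d). On compact subsets of $C\setminus\{p_1,\ldots,p_n\}$ we have $U\to0$. On compact subsets of $\{0<|z_i|\le2\}$, \eqref{eq:size} shows that all terms of $U$ tend to zero, except for the leading parts belonging to monomials with $|\bw|=w_i$. The sum of those leading parts is a polynomial in $\zeta_i^{-1},\bar\zeta_i^{-1}$. It satisfies the recursion for the Taylor polynomial of a solution, and its holomorphic coefficients are $t_i^la_{il}$. It therefore equals $P_a(z_i)$, formed with $A_\nu$. Since $U$ and $\Pi$ are polynomials in $a$, the convergence includes derivatives in $a$.

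Third, $\sigma^1_{\nu,a}$ and its derivatives in $a$ are $O(\rho_\Omega^{k+1})$ in $L^4(\Omega)$ on pieces $\Omega\subset S_{\tau_\nu}(1)$. There we have $\sigma^1_{\nu,a}=\db U+e(\Pi)-A_\nu(U)\overline{\partial U}$. By Definition \ref{def:Pi}, all terms of total weight at most $k$ cancel. There remain finitely many products of total weight greater than $k$, and a Taylor remainder $O(|U|^k|dU|)$. The bound follows from \eqref{eq:size} and the Sobolev inequality.

We now compare with exact discs. Write $u=w[f,A]$ and put
\[
w^0_a=\beta\,w[f+f_{a-a^0},A],\qquad\sigma^0_{\nu,a}=F_A(w^0_a)+\epsilon_\nu.
\]
If a local smoothing $u_\nu$ is given, we take $\epsilon_\nu=F_{A_\nu}(\beta u_\nu)-F_A(\beta u)$. Otherwise we take $\epsilon_\nu=0$. Set $w_{s,a}=(1-s)w^0_a+sw^1_a$ and
\[
\sigma_{\nu,s,a}=(1-s)\sigma^0_{\nu,a}+s\sigma^1_{\nu,a}+\mathbf 1_\nu\big(F_A(w_{s,a})-(1-s)F_A(w^0_a)-sF_A(w^1_a)\big),
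\]
where $\mathbf 1_\nu$ is the indicator function of $\bigcup_i\{|z_i|\ge|t_i|^{1/2}\}$. All the maps $w_{s,a}$ have $k$-jets $P_a$. So the last bracket and its derivatives in $(s,a)$ are $O(|z_i|^{k+1})$ in the cylindrical metric. We have thus obtained data (a)--(d) satisfying (II).

A local smoothing gives zeros of the obstruction map at $s=0$. Proposition \ref{prop:transport} carries them to zeros at $s=1$, which are zeros of $\Pi$. Conversely, apply the proposition with $1-s$ in place of $s$. It carries zeros of $\Pi$ to zeros at $s=0$. There the sources vanish on $S_{\tau_\nu}(1)$, so we obtain a local smoothing of $u$.
\end{proof}

\subsection{Examples}\label{subsec:examples}

We use two classical facts about the linear map \eqref{eq:residue}. Its kernel consists of the polar parts of meromorphic maps. Its restriction to the variables with $l\le m_i$ is surjective exactly when $\sum m_ip_i$ is non-special.

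\subsubsection{General attaching points}

\begin{Theorem}\label{thm:general}
Let $C$ be a non-singular ghost of genus $g\ge1$.
\begin{enumerate}[\normalfont(i)]
\item If it is locally smoothable, then $u$ matches a non-constant meromorphic map.
\item If $u$ matches a meromorphic map with non-special polar divisor, then $u$ has a local smoothing along every sequence $A_\nu\to A$.
\end{enumerate}
\end{Theorem}

\begin{proof}
If $a_{il}(u)=0$ for all $l\le k$ and some $i$, then $u$ matches a map with polar divisor $2g\,p_i$, with $\mu_i=0$. This divisor is non-special. So we may assume that $a(u)\ne0$ in (i), and that all $m_i\le k$ in (ii). For $m_i\le k$, matching at $p_i$ means that $a_{il}(u)=0$ for $l<m_i$ and $a_{im_i}(u)=\mu_ih_i$.

(i) Take $b_\nu=t_\nu\cdot a_\nu$ from Theorem \ref{thm:polynomial} and put $s_\nu=|b_\nu|\to0$. Along a subsequence, $b_\nu/s_\nu\to b\ne0$. The nonlinear terms of $\Pi$ are $O(s_\nu^2)$, so $b$ is the polar part of a meromorphic map $h$. If $m_i>0$, then $t_{\nu,i}^{m_i}a_{\nu,im_i}/s_\nu\to h_i\ne0$. Hence $s_\nu/t_{\nu,i}^{m_i}$ is bounded, and we may assume that it converges to some $\mu_i$. Dividing $b_{\nu,il}$ by $t_{\nu,i}^l$ now shows that $u$ matches $h$.

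(ii) Keep $j=0$ and take positive numbers $s=s_\nu\to0$. If $m_i=0$, put $t_i=s^2$. If $m_i>0$, choose $t_i$ with $t_i^{m_i}=s/\mu_i$ when $\mu_i\neq0$, and with $t_i^{m_i}=s|\log s|$ when $\mu_i=0$. For $l>m_i$, set $b_{il}=t_i^la_{il}(u)$, which is $o(s)$. For $l\le m_i$, write $b_{il}=s\,c_{il}$.

As a function of $c$, the map $\Pi/s$ converges in $C^1_{\rm loc}$ to a surjective linear map which vanishes at the polar part of $h$. Hence $\Pi$ has zeros $c_\nu$ converging to this polar part. The corresponding jets $b_{il}/t_i^l$ converge to $a(u)$, so Theorem \ref{thm:polynomial} applies.
\end{proof}

Under the hypothesis of Theorem \ref{thm:C}, a non-constant meromorphic map with poles only at the $p_i$ has a polar divisor of degree greater than $g$. That divisor contains a non-special one of degree $g$, so it is non-special. This proves Theorem \ref{thm:C}.

\subsubsection{Model ghosts}

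Fix positive integers $d_i$ and put $\Delta=\sum p_i/d_i$, as in \cite[\S4]{RS1}. Give $a_{il}$ the degree $d_il$. The model ghost condition of \cite{RS1}, imposed on the holomorphic Taylor series of the branches, reads as follows. For each $\ell$, there is $h_\ell\in H^0(C,\clO(\lfloor\ell\Delta\rfloor))^N$ whose coefficient of $\zeta_i^{-l}$ is $a_{il}$ whenever $d_il=\ell$. Let $m$ be the least $\ell$ with $h^0(\lfloor\ell\Delta\rfloor)\ge2$, and let $M$ be the least $\ell$ for which $\lfloor\ell\Delta\rfloor$ is non-special.

\begin{Corollary}\label{cor:model}
If $M<2m$ and $u$ satisfies the model ghost condition, then $u$ has a local smoothing along every sequence $A_\nu\to A$.
\end{Corollary}

\begin{proof}
Since $\lfloor(M-1)\Delta\rfloor$ is special, $d_il\le M$ implies $l<2g$. Put $t_i=s^{d_i}$. Let $b$ be the polar part of $\sum_{m\le\ell\le M}s^\ell h_\ell$, together with the entries $t_i^la_{il}(u)$ of degree greater than $M$. Then $b=t\cdot a_s$ with $a_s\to a(u)$. We have $\Pi(b)=O(s^{M+1})$, because $2m>M$. The linear part of $\Pi$ is surjective on the variables of degree at most $M$. So a correction of size $O(s^{M+1})$ in these variables gives a zero of $\Pi$. It changes $a_s$ by $O(s)$.
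\end{proof}

\subsubsection{An example with a nonlinear term}

\begin{Example}\label{ex:quartic}
Let $J$ be the structure on $\bC^3$ whose holomorphic maps satisfy
\[
\db v^1=\db v^2=0,\qquad\db v^3=\overline{v^1\partial v^2-v^2\partial v^1}.
\]
Let $C$ be the plane quartic $x^4+y^4=1/16$, with its four points $p_i$ at infinity and $\zeta_i=1/x$. Let $\lambda_i$ be the value of $y/x$ at $p_i$. The form $\omega=x\,dy-y\,dx$ is holomorphic on $C$, with simple zeros at the $p_i$. Since $2\sum p_i$ is non-special, we can solve $\db f=\bar\omega$ away from the $p_i$ with $f=c_i\zeta_i^{-2}+O(|\zeta_i|^{-1})$. For real $t\to0$, the maps $(tx,ty,t^2f)$ are $J$-holomorphic. They converge to the ghost $C$ with branches
\[
u_i(z)=(z,\ \lambda_iz,\ c_iz^2).
\]

These branches are also holomorphic for the standard structure, but they have no local smoothing along $A_\nu=0$. Indeed, Stokes' theorem gives
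\[
-2\pi\sqrt{-1}\,\sum c_i\Res_{p_i}(\zeta_i^{-2}\omega)=\int_C\bar\omega\wedge\omega\ne0.
\]
The same sum vanishes with $1$, $\lambda_i$ or $\lambda_i^2$ in place of $c_i$, by the residue theorem for $x^2\omega$, $xy\omega$ and $y^2\omega$. So these four vectors span $\bC^4$. It follows that the $6$-jets of polynomials without constant term in the components of $u$ form a subspace of codimension $2$ in $\bC^{24}$.

A holomorphic local smoothing of $u$ would give one for each of these polynomials, with the same parameters. By Theorem \ref{thm:polynomial} with $N=1$ and $A=0$, the subspace would then lie in a limit of subspaces of codimension $3$. This is impossible.
\end{Example}

\appendix

\section{Analysis of cokernel elements}\label{app:cokernel}

We prove Lemma \ref{lem:cokernel}. Write $S=S_\tau$ and suppose that $\|v\|_1\le\varepsilon$, with $\varepsilon$ small.

\subsection{An almost flat bundle}

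The substitution $\xi'=\xi-A(v)\bar\xi$ is invertible. It gives $D\xi=\db\xi'+\Gamma\xi'$, where $\Gamma$ is real linear and $|\Gamma|\lesssim|dv|$. At each point, $\xi'\mapsto\operatorname{Re}(\psi\wedge\Gamma\xi')$ is the real part of a complex linear form of norm $\lesssim|\psi||\Gamma|$. That form can be written as $\psi\wedge\Gamma'\xi'$, with $\Gamma'$ complex linear and $|\Gamma'|\lesssim|dv|$. So \eqref{eq:cokernel} becomes
\begin{equation}\label{eq:weak}
\int\psi\wedge(\db+\Gamma')\xi'=0\quad\text{whenever }\xi'(q)=0.
\end{equation}

Cover $S$ by the necks at the nodes of $C$, the discs $\{|\zeta_i|<1\}$ (which contain $\{|z_i|\ge1\}$), and finitely many fixed discs in $C\cap\{\varrho>1/2\}$. On each of these sets, $\db$ has a uniformly bounded right inverse (see \S\ref{subsec:linear-proof}). By contraction, each set carries a matrix function $G_\alpha$ with
\[
\db G_\alpha+\Gamma'G_\alpha=0,\qquad\|G_\alpha-1\|_1\lesssim\varepsilon.
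\]
By \eqref{eq:weak}, each $\psi G_\alpha$ is holomorphic, except for at most a simple pole at $q$. The transition matrices $G_\alpha^{-1}G_{\alpha'}$ are holomorphic and equal to $1+O(\varepsilon)$. Thus $\psi$ is a meromorphic $1$-form with values in a holomorphic bundle.

Fix a partition of unity $\chi_\alpha$ for the cover, and give this bundle the Hermitian metric $|\psi|_H^2=\sum\chi_\alpha|\psi G_\alpha|^2$. Its curvature is supported in $C\cap\{\varrho\ge1/2\}$, and it is $O(\varepsilon)$ by the Cauchy estimates. Consider the measure
\[
\mu=\tfrac1{2\pi}\Delta\log|\psi/dw|_H,
\]
which does not depend on the local coordinate $w$. Its total mass is $2g-2$, as one sees by dividing $\psi$ by a holomorphic $1$-form. By the Poincar\'e--Lelong inequality, $\mu$ is at least $-\delta_q$ minus a constant times the size of the curvature. For small $\varepsilon$, therefore, $\mu$ has bounded total variation and
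\begin{equation}\label{eq:mass}
\mu(V)\le2g-\tfrac12\ \text{ for all Borel sets }V,\qquad\mu\ge0\ \text{ on }\{|\zeta_i|<\tfrac12\}.
\end{equation}

\subsection{Growth along the necks}

Put $\varphi=\log|\psi|_H$, using the metric of $S$. Then $\Delta\varphi-2\pi\mu$ is the curvature form of $S$, which is bounded and vanishes on the necks. So $\Delta\varphi$ has bounded total variation.

Let $\Omega$ be a piece, let $\Omega'$ be a slightly larger open set, and let $c_\Omega$ be a median of $\varphi$ on $\Omega'$. For $\kappa>0$, let $\varphi_\kappa$ be the truncation of $\varphi-c_\Omega$ to $[-\kappa,\kappa]$. Then
\[
\int_S|d\varphi_\kappa|^2=-\int_S\varphi_\kappa\,\Delta\varphi\lesssim\kappa.
\]
The Sobolev--Poincar\'e inequality gives $\int_{\Omega'}\varphi_\kappa^4\lesssim\kappa^2$. So the subset of $\Omega'$ where $|\varphi-c_\Omega|\ge\kappa$ has area $\lesssim\kappa^{-2}$, and hence
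\begin{equation}\label{eq:mean}
\int_{\Omega'}|\varphi-c_\Omega|\lesssim1.
\end{equation}
Since $\Delta\varphi+2\pi\delta_q$ is bounded below, the sub-mean value inequality now gives
\begin{equation}\label{eq:sup}
|\psi|\lesssim e^{c_\Omega}\max\big(1,\dist(\cdot,q)^{-1}\big)\quad\text{on }\Omega.
\end{equation}

For $2|t_i|\le r\le1$, let $M_i(r)$ be the mean of $\varphi$ over the circle $|z_i|=r$. On the neck, $\varphi=\log|\zeta_i|+\log|\psi/d\zeta_i|_H$. Jensen's formula and \eqref{eq:mass} give
\begin{equation}\label{eq:slope}
-rM_i'(r)=1+\mu(\{|z_i|>r\})\in[1,\ k+\tfrac12].
\end{equation}
With \eqref{eq:mean}, this shows that $M_i(r)=c_\Omega+O(1)$ whenever the circle lies in $\Omega$. Scale $\psi$ so that $\max_iM_i(1)=0$.

The upper bound in \eqref{eq:slope}, together with \eqref{eq:sup}, gives the inequality in (i). It also bounds $\psi$ on $\{|z_i|\ge1\}$. The holomorphic forms $\psi G_\alpha$ are therefore locally bounded on $E_i\setminus\{0\}$, and the $G_\alpha$ are equicontinuous. This gives a convergent subsequence. Its limit is nonzero by our normalization, which proves (i).

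Suppose that $C$ is non-singular. Then $\Omega_C$ meets every neck. Using a neck with $|t_i|=|t|$, we get $e^{c_{\Omega_C}}\lesssim|t|^{-k-1/2}$. The bound on $\Omega_C$ in (ii) now follows from \eqref{eq:sup}. The bound on the necks follows from the lower bound in \eqref{eq:slope}, starting at $\Omega_C$.

\subsection{A maximum principle}

To prove (iii), consider the line bundle $\omega_{S_\tau}^{-1}(y_3+\cdots+y_L)$. For $\tau=0$, take a normalized component of genus $g'$ with $n'$ special points. The degree of the bundle on it is at least $2g'+n'$: it is $1$ on $E_i$, and at least $3d_Z\ge d_Z+2$ on $Z$. So the bundle is globally generated and has no $H^1$. Its sections therefore extend to nearby $\tau$. This gives finitely many meromorphic vector fields $\vartheta$, with poles bounded by $y_3+\cdots+y_L$. They are bounded where $1/2\le|z_i|\le1$, and $\sum|\vartheta|\gtrsim1$ on all of $S$.

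Put $\xi_l=(v-v(y_l))-A(v)\overline{(v-v(y_l))}$. Then $|\xi_l|$ is comparable to $|v-v(y_l)|$. On $S_\tau(1)$ we have $F_A(v)=0$, so $v$ is smooth there and $|\db\xi_l|\lesssim|dv||\xi_l|$. For each $\vartheta$, form the tensor-valued function
\[
f=\psi(\vartheta)\otimes\xi_2\otimes\cdots\otimes\xi_L.
\]
The zeros of the $\xi_l$ cancel the poles of $\psi$ and $\vartheta$. Thus $f$ is locally bounded, and $|\db f|\lesssim|dv||f|$ holds across these points.

Let $\chi$ be a fixed cutoff function, equal to $1$ on $S_\tau(1/2)$ and supported in $S_\tau(1)$. Since $\chi f$ vanishes somewhere, Lemma \ref{lem:linear} gives
\[
\sup|\chi f|\lesssim\|\db(\chi f)\|\lesssim\varepsilon\sup|\chi f|+\max_i\sup_{1/2\le|z_i|\le1}|f|.
\]
The last term is bounded by (i), and the first can be absorbed for small $\varepsilon$. Summing over $\vartheta$ proves (iii).\qed

\section{The uniform estimate and patching}\label{app:standard}

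\subsection{Proof of Lemma \ref{lem:linear}}\label{subsec:linear-proof}

Let $\alpha$ be a $1$-form on a neck, with Euclidean norm $|\alpha|_z$ in the coordinate $z$. Then
\begin{equation}\label{eq:half}
\|\alpha\|^4=\int|\alpha|_z^4\,\frac{|z|^2}{\varrho^2}\,d^2z\le\int|\alpha|_z^4\,d^2z,
\end{equation}
and similarly for $w$. Split a $(0,1)$-form into its parts on $\{|z|\ge|w|\}$ and on $\{|w|>|z|\}$. Apply the Cauchy transform in $z$ to the first part and in $w$ to the second. By \eqref{eq:half} and the Calder\'on--Zygmund inequality, this is a uniformly bounded right inverse $T$ of $\db$ on the neck. On the disc $\{|\zeta_i|<1\}\subset S_\tau$ the same construction works, with a right inverse of $\db$ on the sphere $E_i$ in place of the transform in $z_i$.

On a neck, $\xi-T\db\xi$ is holomorphic. It is thus the sum of a holomorphic function of $z$ and one of $w$. By \eqref{eq:half}, its norm on $\{\varrho\le1/2\}$ is controlled by its values on $\{\varrho=3/4\}$. Together with interior elliptic estimates, this gives
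\[
\|\xi\|_1\lesssim\|\db\xi\|+\sup_{\{\varrho\ge1/4\}}|\xi|.
\]

Suppose that the estimate of the lemma fails along $\tau_\nu\to0$. Then there are pairs with $\|\xi_\nu\|_1+|\theta_\nu|=1$ and $\db\xi_\nu+e(\theta_\nu)\to0$. By \eqref{eq:osc}, a subsequence converges uniformly to a solution of $\db\xi+e(\theta)=0$ on $S_0$ with $\xi(q)=0$. The choice of $e$ forces $\theta=0$ and $\xi=0$. This contradicts the last display. Surjectivity follows, since the operator has index zero by Riemann--Roch. The proof on $C$ is the same.\qed

\subsection{Proof of Proposition \ref{prop:global}}\label{subsec:global-proof}

A versal deformation of $\sC$ can be chosen so that it restricts to $S_\tau(r)$ near each ghost. Given a smoothing, restrict it to this region and take $x_\nu=u_\nu(q)$. This proves necessity.

For sufficiency, observe first that a ghost of genus $0$ always has a local smoothing along $(A_{J_\nu,x})$. Indeed, the obstruction space is zero, so we may apply Lemma \ref{lem:kuranishi} to the source $F_A(\beta u)$. The same argument smooths a node between non-constant components, after inserting a constant sphere.

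A simple map has only finitely many critical points and non-injective points on its non-constant components \cite[Appendix E]{MS}. Near each of these which is not a node, Lemma \ref{lem:discs} gives $J_\nu$-holomorphic discs converging to $u$.

Join all these local solutions to $u$ by cutoff functions. We obtain maps $u_\nu$ from smooth curves which converge to $u$. Let $\ell_\nu$ be the $J_\nu$-linear part of $du_\nu$. Then $du_\nu-\ell_\nu$ tends to zero in $C^\infty$. It is supported in a fixed compact set $K$, all of whose points are injective immersed points of $u$.

Near $K$, choose convergent left inverses $\pi_\nu$ of $\ell_\nu$. The endomorphism $(du_\nu-\ell_\nu)\pi_\nu$ of $u_\nu^*TX$ is supported in $K$. Extend it to an endomorphism $\Xi_\nu\to0$ of $TX$, using a tubular neighborhood of fixed size which meets no other part of the image of $u_\nu$. Then $du_\nu=(1+\Xi_\nu)\ell_\nu$ everywhere. Hence $u_\nu$ is holomorphic for $(1+\Xi_\nu)J_\nu(1+\Xi_\nu)^{-1}$, and these structures converge to $J$.\qed

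\end{document}
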